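# Phase transition and polynomial ergodicity of the Anderson $\Phi^4_2$ model on the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stochastic quantization equation of the $\Phi^4_2$ model with a spatial white noise potential on the whole plane. On the torus this dynamics is known to mix exponentially fast. We show that in infinite volume, for every coupling $\lambda$ and disorder strength $\sigma$, there is a critical mass above which the invariant measure is unique and below which it is not. Whatever the mass, no invariant measure has a spectral gap. At large mass, the expected distance between the extremal solutions lies between $t^{-C\lambda/\sigma^2}$ and $t^{-c\lambda/\sigma^2}$ with universal constants $c$ and $C$, although it decays faster than any power in almost every fixed environment. The whole high temperature phase is thus a Griffiths phase.

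## 1. Introduction

Let $\xi$ be a white noise on $\mathbb R^2$ and $\zeta$ an independent spacetime white noise. We study the equation
$$\partial_tu+(\mathcal H+m)u+\lambda:\!u^3\!:\;=\sqrt2\,\zeta,\qquad \mathcal H=-\Delta+\sigma\xi,\tag{1.1}$$
on the whole plane, with $\lambda,\sigma>0$ and $m\in\mathbb R$. It is the Langevin dynamics of a $\Phi^4_2$ field whose mass, which plays the role of the temperature, fluctuates independently from point to point. Both the Anderson Hamiltonian $\mathcal H$ and the cube have to be renormalized. In finite volume the Gibbs measure was built in [BDZ23, EMR24]. Eulry and Mouzard [EM25] then proved that on the torus, for almost every $\xi$, solutions are global and converge exponentially fast to a unique invariant measure. Their rate depends on the environment and on the volume. We turn to infinite volume, where phase transitions and the effects of disorder become visible.

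Without disorder, strong solutions were constructed in [DD03] and extended to the plane in [MW17]. Exponential mixing on the torus is due to Tsatsoulis and Weber [TW18]. On the plane there are several phases at low temperature [GJS75], and relaxation is exponential whenever the susceptibility is finite [BD24, BDW25]. See [DHYZ25] for three dimensions at high temperature. For disordered lattice systems, Griffiths [G69] observed that rare ordered regions leave a trace in the high temperature phase. They also slow down the Glauber dynamics: in part of this phase, the averaged autocorrelation of the planar dilute Ising model decays like $\exp(-c(\log t)^2)$ [DRS88, CMM97, ACC98]. For the continuum model with Gaussian random mass, such effects have been discussed by non-rigorous methods, see [D99]. We know of no rigorous result on the phases or the relaxation of (1.1) in infinite volume. One obstacle is that the spectrum of $\mathcal H$ is all of $\mathbb R$ [HsL26]. There is no Anderson free field to perturb around, and no mass is large enough to make the model weakly coupled everywhere.

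We write $\mathbb E$ for the expectation over both noises and $\mathbf E$ for the expectation given $\xi$. As a preliminary, Theorem 3.5 shows that (1.1) defines a Markov process and that all solutions on $t>0$ lie between two extremal ones $u^-\le u^+$. The continuous function $w_t=u^+_t-u^-_t$ therefore bounds the difference of any two solutions driven by the same noise. We set
$$\rho(t)=\mathbb E\,w_t(0).$$
Our first result, Theorem 7.2, is that for all $\lambda,\sigma>0$ there is a finite critical mass $m_c$. The invariant measure is almost surely unique for $m>m_c$ and almost surely not unique for $m<m_c$. Our second result, Theorem 5.2, is that for every $m$, almost surely no invariant measure has a spectral gap. The main result, Theorem 6.3, identifies what replaces exponential mixing. There are universal constants $c,C>0$ such that for $m\ge m_0(\lambda,\sigma)$ and large $t$,
$$t^{-C\lambda/\sigma^2}\le\rho(t)\le t^{-c\lambda/\sigma^2},$$
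while $\mathbf E\,w_t(0)$ almost surely decays faster than any power. So the averaged relaxation is polynomial, and raising the temperature does not improve the order of its exponent. The reason is that a potential well of depth $A$ and radius $A^{-1/2}$ has probability $e^{-cA/\sigma^2}$, and holds the sign of the field for a time $e^{cA/\lambda}$. We do not identify the exact exponent. We also give no upper bound on the rate for $m_c<m<m_0$.

The proofs rest on a decomposition of the environment. After an exponential transform as in [HL15], $\mathcal H$ becomes a uniformly elliptic operator with Hölder coefficients, plus a potential which is small outside a sparse set and has Gaussian tails in $L^2$. Splitting the noise into a bounded rough part and a growing regular part goes back to [GH19], and was used for $\mathcal H$ in [MZ26]. We truncate wavelet coefficients instead, which gives the sparsity and the correct tails. By monotonicity, the dynamics up to time $t$ is compared with a dynamics on a torus of side $(\log t)^2$ carrying a strong boundary field. Following Bauerschmidt and Dagallier [BD24], we bound the Poincaré constant of this torus through its two-point function, using the inequality of Ding, Song and Sun [DSS23]. The two-point function is expanded along self-avoiding chains of bad squares, as in Anderson localization [AM93]. The low temperature phase comes from the random cluster representation of [GPPS25] and a semiclassical estimate in one rectangle, which replaces reflection positivity.

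Section 2 contains the decomposition and Section 3 the solution theory. Section 4 relates the dynamics to finite volume Gibbs measures. We prove the lower bound and the absence of a gap in Section 5, the upper bound in Section 6, and the phase transition in Section 7. The appendices collect heat kernel bounds and the classical facts that we use.

## 2. Renormalization and decomposition of the environment

Set $\kappa=10^{-2}$, $\beta=10^{-4}$ and $Q_z=z+[0,1]^2$ for $z\in\mathbb Z^2$. A family of local norms is *tempered* if the norm near $Q_z$ is $O(\langle z\rangle^a)$ for every $a>0$. The state space $\mathcal X$ consists of the distributions with tempered $\mathcal C^{-\beta}$ norms. A subscript $\varepsilon$ denotes mollification at scale $\varepsilon$ by a fixed smooth compactly supported kernel.

Let $Z$ be the stationary solution of $(\partial_t-\Delta+1)Z=\sqrt2\zeta$. All Wick powers use the counterterm of $Z$, that is $:\!u^k\!:\,=\sum_j\binom kj:\!Z^j\!:(u-Z)^{k-j}$. On a torus this differs from the convention of [EM25] by a bounded mass term. We consider
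$$\partial_tu-\Delta u+Vu+\lambda:\!u^3\!:\;=H+\sqrt2\,\zeta.\tag{2.1}$$
Equation (1.1) is the limit as $\varepsilon\to0$ of (2.1) with $H=0$ and $V=V^\varepsilon:=\sigma\xi_\varepsilon+\frac{\sigma^2}{2\pi}\log\frac1\varepsilon+m$. The field $u(\ell^2t,\ell x)$ solves the same problem with parameters
$$\ell^2\lambda,\qquad \ell\sigma,\qquad m_\ell=\ell^2\Big(m+\frac{\sigma^2-3\lambda}{2\pi}\log\frac1\ell\Big).\tag{2.2}$$
We may therefore assume that $\lambda$ and $\sigma$ are small, and this does not change $\lambda/\sigma^2$. If $|m|$ is large, we can moreover arrange that $m_\ell=\pm1$.

An *environment* is a pair $(Y,W)$ such that $\|Y\|_{\mathcal C^{1-\kappa}(\mathbb R^2)}\le1$ and $W$ has tempered $\mathcal C^{1/2}$ norms. It is *regular* if $V_Y:=\Delta Y+|\nabla Y|^2$ is locally Hölder. It then represents the potential $V_Y+W$.

**Proposition 2.1.** *For every $\delta\in(0,1)$ there are $c,\sigma_0>0$ such that, for $\sigma\le\sigma_0$, the potential $V^\varepsilon$ is represented by a regular environment $(Y^\varepsilon,W^\varepsilon)$ with the following properties.*

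1. *We have $\|Y^\varepsilon\|_{\mathcal C^{1-\kappa}}\le\delta$, and $(Y^\varepsilon,W^\varepsilon-m)$ does not depend on $m$. The pair converges in probability, locally in $L^\infty\times\mathcal C^{1/2}$, to an environment $(Y,W)$. Each moment of $\|W\|_{\mathcal C^{1/2}(Q_z)}$ is bounded uniformly in $z$.*
2. *There are random variables $\nu_z\ge0$, whose range of dependence is an absolute constant, such that $\|W-m\|_{L^2(Q_z)}\le\delta+\nu_z$, and $\|W-m\|_{\mathcal C^{1/2}(Q_z)}\le\delta$ if $\nu_z=0$. With $\bar\nu_z=\max_{|z'-z|\le5}\nu_{z'}$, every finite $A\subset\mathbb Z^2$ satisfies*
$$\mathbb E\prod_{z\in A}\mathbf 1_{\nu_z>0}\,e^{c\bar\nu_z^2/\sigma^2}\le e^{-c|A|/\sigma^2}.\tag{2.3}$$

*Proof.* Let $(\varphi_i)$ be an orthonormal basis of compactly supported $C^3$ wavelets, with levels $j_i\ge0$. For the exponents used below, $\|f\|_{\mathcal C^\alpha}\asymp\sup_i2^{j_i(1+\alpha)}|f(\varphi_i)|$. Let $b$ be a small multiple of $\delta$. Define $\Pi_\alpha f$ by replacing each coefficient $f(\varphi_i)$ by the nearest number of modulus at most $b2^{-j_i(1+\alpha)}$. Thus $\|\Pi_\alpha f\|_{\mathcal C^\alpha}\le Cb$.

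*Step 1.* Put $\eta=\Pi_{-1-\kappa}(\sigma\xi)$ and $h=\sigma\xi-\eta$. The coefficients $\eta_i$ are independent, symmetric and bounded by $|\sigma\xi(\varphi_i)|$. The coefficients $h_i$ are independent, and
$$\mathbb P(h_i\ne0)+\mathbb E\big[e^{h_i^2/4\sigma^2}-1\big]\le C\exp(-b^24^{\kappa j_i}/4\sigma^2).\tag{2.4}$$
Only $O(4^j)$ wavelets of level $j$ meet $Q_z$, so this bound is summable over them. In particular $h$ is locally a finite sum, and its local $C^1$ norms have all moments.

*Step 2.* Let $K$ be a compactly supported truncation of the Green function, so that $-\Delta K*f=f+K_0*f$ with $K_0\in C_c^\infty$. Put $Y'=-K*\eta_\varepsilon$ and $U=|\nabla Y'|^2-\frac{\sigma^2}{2\pi}\log\frac1\varepsilon$. We claim that $U$ converges in probability in $\mathcal C^{-1/4}_{\rm loc}$. We also claim that, given $s_0>0$ and for small $\sigma$,
$$\mathbb P\big(\|U\|_{\mathcal C^{-1/4}(Q_z)}>s\big)\le Ce^{-cs^4/\sigma^2},\qquad s\ge s_0,\tag{2.5}$$
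uniformly in $\varepsilon$ and $z$.

The quantity $\|\nabla K_\varepsilon\|_{L^2}^2-\frac1{2\pi}\log\frac1\varepsilon$ converges, $|\nabla K_\varepsilon*\varphi_i|\le C$, and $\sigma^2-\mathbb E\eta_i^2$ is locally summable. Hence $\mathbb EU$ is $O(\sigma^2)$ and converges uniformly. Let $P_J$ project on the levels below $J$, and let $U_J$ be the centred version of $|\nabla K_\varepsilon*P_J\eta|^2$. Then $U_0=0$. Since $\|P_J\eta\|_{\mathcal C^{-1+\kappa}}\le C2^{2\kappa J}$, we have the deterministic bound $|U_J|\le C2^{4\kappa J}$.

Let $\varphi$ be an $L^1$-normalized test function at scale $2^{-j}$. Then $(U-\mathbb EU-U_J)(\varphi)$ is a centred quadratic form in the $\eta_i$. Its matrix is $A-P_JAP_J$, where $A=\sum_k(\partial_kK_\varepsilon*)^*\varphi\,(\partial_kK_\varepsilon*)$. As $\|1-P_J\|_{L^2\to H^{-1/8}}\le C2^{-J/8}$,
$$\|A-P_JAP_J\|_{HS}^2\le C2^{-J/4}\iint\frac{|\hat\varphi(k-k')|^2}{\langle k\rangle^2\langle k'\rangle^{7/4}}\,dk\,dk'\le C2^{-J/4}2^{3j/8}.$$
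The Hanson–Wright inequality [RV13] bounds the $L^p(\Omega)$ norm of such a form by $C\sigma^2p$ times the Hilbert–Schmidt norm. Summing over wavelets, we get for large $p$
$$\big\|\,\|U-\mathbb EU-U_J\|_{\mathcal C^{-1/4}(Q_z)}\big\|_{L^p(\Omega)}\le C\sigma^2p\,2^{-J/8}.$$
This gives convergence, because each $U_J$ converges. Now take the largest $J$ with $C2^{4\kappa J}\le s/2$, or $J=0$ if there is none. The probability in (2.5) is at most $C\exp(-cs2^{J/8}/\sigma^2)$, and $2^{J/8}\ge cs^3$ since $32\kappa<1/3$.

*Step 3.* Put $h'=U-\Pi_{-1/2}U$, and let $N$ be the $\mathcal C^{-1/4}$ norm of $U$ on a fixed neighbourhood of $Q_z$. Only levels with $b2^{j/4}\le CN$ contribute to $h'$ on $Q_z$. So on $Q_z$ we have $h'=0$ if $N<b/C$, and always $|h'|\le CN^2/b$ and $|\nabla h'|\le CN^6/b^5$.

By the contraction principle, the equation
$$(1-\Delta)X=\Pi_{-1/2}U+2\nabla Y'\cdot\nabla X+|\nabla X|^2$$
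has a unique solution with $\|X\|_{\mathcal C^{3/2}(\mathbb R^2)}\le Cb$. By compactness and uniqueness, $X$ converges in $C^1_{\rm loc}$ as $\varepsilon\to0$. Set
$$Y^\varepsilon=Y'+X,\qquad W^\varepsilon=m+h_\varepsilon-h'-X-K_0*\eta_\varepsilon.$$
Expanding $V_{Y^\varepsilon}$ gives $V_{Y^\varepsilon}+W^\varepsilon=V^\varepsilon$, and the first assertion follows.

In the limit, put $\nu_z=\|h\|_{L^2(Q_z)}+\|h'\|_{L^2(Q_z)}$. It depends only on the coefficients of $\xi$ near $z$. By (2.4) and (2.5), $\mathbb P(\nu_z>0)\le Ce^{-c/\sigma^2}$ and $\mathbb Ee^{c\nu_z^2/\sigma^2}\le C$. Split $A$ into a bounded number of classes of distant points. Hölder's inequality then gives (2.3), with a smaller $c$. ∎

From now on $\delta$ is an absolute constant, small enough for finitely many conditions below. Constants that multiply $\delta$ never depend on it.

## 3. Well-posedness theory on the plane

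### 3.1. The remainder equation

Fix an environment and let
$$\mathcal L=\Delta+2\nabla Y\cdot\nabla=e^{-2Y}\nabla\cdot e^{2Y}\nabla,\qquad\mathcal H_Y=-e^Y\mathcal Le^{-Y}.$$
The operator $\mathcal H_Y$ is self-adjoint and nonnegative on $L^2$. It equals $-\Delta+V_Y$ in the regular case. Put $\psi_t=\sqrt2\int_{-\infty}^te^{-(t-s)(\mathcal H_Y+1)}\zeta(ds)$.

**Lemma 3.1.** *For $k\le3$, the variables $\sup_{t\in[s,s+1]}\|:\!\psi_t^k\!:\|_{\mathcal C^{-\beta}(B_1(x))}^{1/k}$ have Gaussian tails, uniformly in $s$, $x$ and $Y$. If $Y_n\to Y$ locally uniformly, the Wick powers converge locally in probability.*

*Proof.* The bound for $Z$ is classical [MW17, TW18]. The Gaussian field $\psi-Z$ has kernel $\sqrt2e^{-t}k_t$, where $k_t=e^{-t\mathcal H_Y}-e^{t\Delta}$. For $t\le1$, the spectral theorem and the Gaussian upper bound give $\|\partial_tk_t\|_{L^2\to L^\infty}\le Ct^{-3/2}$. Together with Lemma A.1(2), this shows that $\psi-Z$ has bounded variance, and that its increments have variance at most $C(|x-y|+|t-s|^{2/5})$. So its local $C_t\mathcal C^{1/3}$ norms have Gaussian tails. The variance of the difference of the fields built from $Y_n$ and $Y$ tends to zero by dominated convergence. We conclude with the binomial formula. ∎

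The substitution $u=\psi+\lambda^{-1/2}e^Yv$ turns (2.1), with $V=V_Y+W$, into
$$\partial_tv-\mathcal Lv+e^{2Y}v^3=F_0+F_1v+F_2v^2,\tag{3.1}$$
where
$$F_2=-3\sqrt\lambda e^Y\psi,\qquad F_1=-W-3\lambda:\!\psi^2\!:,\qquad F_0=\sqrt\lambda e^{-Y}\big(H+(1-W)\psi-\lambda:\!\psi^3\!:\big).$$
A *solution* on a spacetime cylinder is a function in $C_t\mathcal C^{5/4}_{\rm loc}$ satisfying (3.1) in the sense of distributions. This makes sense for every environment. For a regular one it is the usual notion of [DD03], and it is local. In particular, suppose the potential and noise of a torus agree with those of the plane on a square. Then a solution on the torus yields a solution of (3.1) in that square.

### 3.2. A priori estimate

The next bound adapts the energy method of [MW17], in a local form in the spirit of [MoW20]. We write $\|F\|=\sum_j\|F_j\|_{L^{404}_t\mathcal C^{-\beta}}$.

**Proposition 3.2.** *Let $v$ solve (3.1) on $(s,t]\times B$, where $B$ is a ball. Let $s'>s$, and let $B'$ be a smaller concentric ball. Then*
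$$\sup_{r\in[s',t]}\|v_r\|_{\mathcal C^{4/3}(B')}\le C(1+\|F\|)^C,$$
*where $C$ depends only on the shape of the cylinders. One can take $s'=s$ if $v$ extends continuously by zero at time $s$.*

*Proof.* Take $s=0$, an even integer $p$, and a cutoff $\chi$ supported in $B$. Put
$$E=\int e^{2Y}\chi^{p+2}v^p,\qquad I=\int(\chi v)^{p+2},\qquad J=\int\chi^{p+2}v^{p-2}|\nabla v|^2.$$
Testing (3.1) against $e^{2Y}\chi^{p+2}v^{p-1}$ gives
$$\tfrac1pE'+c(I+J)\le CJ^{1/2}I^{\frac p{2p+4}}+\sum_j|\langle e^{2Y}F_j,g_j\rangle|,\qquad g_j=\chi^{p+2}v^{p-1+j}.$$
By Hölder's inequality, $\|g_j\|_{L^1}\le C(1+I)^{\frac{p+1}{p+2}}$ and $\|g_j\|_{W^{1,1}}\le C(1+I+J)$. Therefore
$$|\langle e^{2Y}F_j,g_j\rangle|\le C\|F_j\|_{\mathcal C^{-\beta}}\|g_j\|_{L^1}^{1/2}\|g_j\|_{W^{1,1}}^{1/2}\le C\|F_j\|_{\mathcal C^{-\beta}}(1+I+J)^{1-\frac1{2p+4}}.\tag{3.2}$$
Young's inequality yields
$$E'+c(I+J)\le\Xi:=C\Big(1+\sum_j\|F_j\|_{\mathcal C^{-\beta}}\Big)^{2p+4}.\tag{3.3}$$
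Since $E\le CI^{p/(p+2)}$, comparison with an ODE gives $E(r)\le Cr^{-p/2}+\int_0^r\Xi$. The first term can be dropped if $v_0=0$.

Take $p=2$ and $p=200$. On a smaller cylinder, $v$ is then polynomially bounded in $L^2_tH^1\cap L^\infty_tL^{200}$, hence in $L^{18}_tW^{1/10,18}$ by interpolation. So $v^3$ and the right side of (3.1) are bounded in $L^8_tB^{-\beta}_{8,\infty}$. Write Duhamel's formula for $v$ times a spacetime cutoff, and apply Lemma A.1(1). The roughest new term is $\nabla\chi\cdot\nabla v\in L^{18}_tB^{-9/10}_{18,\infty}$, and we obtain a bound in $L^\infty_t\mathcal C^{1/2}$. On a still smaller cylinder this term lies in $L^\infty_t\mathcal C^{-1/2}$, and the same argument gives $L^\infty_t\mathcal C^{4/3}$. ∎

The equation then gives equicontinuity in time. So if $Y_n\to Y$ locally uniformly and $\|F^n-F\|\to0$ locally, every sequence of solutions has a subsequence converging locally in $C_t\mathcal C^{5/4}$ to a solution. We refer to this as *compactness*.

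**Lemma 3.3.** *Let $v,v'$ solve (3.1) with the same $F_1,F_2$ and with $F_0\le F_0'$. Put $d=v-v'$ and $P=e^{2Y}(v^2+vv'+v'^2)-F_1-F_2(v+v')$. Then $d\le0$ in each of the following cases.*

1. *The domain is a time interval times a square, both solutions are defined in a neighbourhood of it, and $d\le0$ on its parabolic boundary.*
2. *The domain is $(0,t]\times\mathbb R^2$, $d$ is tempered and continuous up to time $0$ with $d_0\le0$, and $P$ has tempered $L^8_t\mathcal C^{-\beta}$ norms.*

*Proof.* We have $\partial_td-\mathcal Ld+Pd\le0$. As in (3.2), a function $g$ supported in a fixed ball satisfies
$$|\langle e^{2Y}P,g^2\rangle|\le\epsilon\|g\|_{H^1}^2+C_\epsilon\|P\|_{\mathcal C^{-\beta}}^{4/3}\|g\|_{L^2}^2.$$
The first case follows by testing against $e^{2Y}d_+$ and applying Gronwall's lemma.

In the second case, test against $e^{2Y}\omega^2d_+$ with $\omega=e^{-(1+r)\langle x\rangle}$, where $r$ is the time. With a partition of unity $\sum_z\chi_z^2=1$, and $\|\cdot\|_z$ the $\mathcal C^{-\beta}$ norm near $z$, we get
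$$\frac d{dr}\int e^{2Y}\omega^2d_+^2\le\sum_z\big(C+C\|P_r\|_z^{4/3}-c\langle z\rangle\big)\|\chi_z\omega d_+\|_{L^2}^2.$$
The function $\Gamma(r)=\sum_z\langle z\rangle^{-4}\|P_r\|_z^8$ is integrable, and $\|P_r\|_z^{4/3}\le\Gamma^{1/6}\langle z\rangle^{2/3}$. So the bracket is at most $C(1+\Gamma)$, and Gronwall's lemma applies again. ∎

**Lemma 3.4.** *There is an absolute constant $M_0$ with the following property. Let $M\ge M_0$, and let $v$ solve (3.1) on $(-1,0]\times B_1$. If $F_0-Me^{-Y}$, $F_1$ and $F_2$ have $L^\infty_t\mathcal C^{-\beta}$ norms at most $M^{1/6}$, then $v(0,0)\ge M^{1/3}/3$.*

*Proof.* Suppose this fails along a sequence $M\to\infty$. Put $\ell=M^{-1/3}$ and consider $\ell v(\ell^2t,\ell x)$. The three rescaled coefficients have local norms $O(\ell^{1/2-\beta})$. Along a subsequence, $Y(\ell\,\cdot)$ tends to a constant $y\in[-1,1]$. By compactness we obtain a bounded solution of $\partial_tv-\Delta v+e^{2y}v^3=e^{-y}$ on $(-\infty,0]\times\mathbb R^2$. Comparison with the ODE shows that it equals $e^{-y}>1/3$, a contradiction. ∎

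### 3.3. Global solutions and extremal invariant measures

**Theorem 3.5.** *Let $\lambda,\sigma>0$ and $m\in\mathbb R$.*

1. *For $u_0\in\mathcal X$, the regularized solutions converge in probability in $C((0,\infty),\mathcal C^{-\beta}_{\rm loc})$. For almost every $\xi$, the limit defines a Markov semigroup $(P_t)$ on $\mathcal X$.*
2. *Among all solutions on $t>0$ there are a minimal one $u^-$ and a maximal one $u^+$. For $t\ge1$, the function $w_t=u_t^+-u_t^-$ has bounded moments locally in $\mathcal C^{1-\kappa}$. Moreover $\mathbf Ew_t(x)$ is nonincreasing in $t$.*
3. *The laws of $u_t^\pm$ given $\xi$ converge to invariant measures $\mu^\pm$. If $\rho(\infty)=0$, then almost surely there is a unique invariant measure, and it attracts every initial condition. If $\rho(\infty)>0$, then almost surely $\mu^+\neq\mu^-$.*

*Proof.* Put $y_t=e^{t\mathcal L}v_0$, where $v_0=\sqrt\lambda e^{-Y}(u_0-\psi_0)$. By Lemma A.1, the local $\mathcal C^{2\beta}$ norms of $t^{3\beta/2}y_t$ are tempered. So $v-y$ must solve an equation of the form (3.1), with zero initial datum and tempered $\|F\|$.

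For periodic coefficients, Picard iteration solves this equation in $C_t\mathcal C^{5/4}$, and the solution is global by Proposition 3.2. We cut off and periodize the coefficients, let the period grow, and obtain a solution on the plane by compactness. Every solution is tempered by Proposition 3.2, so it is unique by Lemma 3.3. Compactness and uniqueness show that it depends continuously on $(Y,F,y)$ for local convergence. With Proposition 2.1 and Lemma 3.1, this proves the convergence. The Markov property follows from uniqueness and the independence of the increments of $\zeta$.

Let $s>0$. By Proposition 3.2, some smooth tempered function dominates at time $s$ all solutions of (3.1) on $(0,\infty)\times\mathbb R^2$. The solution started from it at time $s$ dominates them at all later times. Any limit point as $s\to0$ is therefore a maximal solution. The minimal one is built in the same way, and the moment bounds follow from Proposition 3.2.

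Solutions on $t>0$ are exactly the trajectories that follow the flow after each positive time. So $u^\pm$ do not depend on the choice of $(Y,W)$, and they are covariant under translations and under the scaling (2.2). By symmetry, $\mathbf Ew_t(f)=2\mathbf Eu_t^+(f)$ for every test function $f$.

The maximal solution on $(s,\infty)$ decreases as $s\downarrow-\infty$, which gives the monotonicity in $t$. Its limit $\bar u^+$ is an adapted stationary solution. Let $\mu^+$ be its law at a fixed time, and define $\bar u^-$ and $\mu^-$ likewise. Every stationary solution lies between $\bar u^-$ and $\bar u^+$, and $\mu^+=\mu^-$ if and only if these two coincide. The event $\{\mu^+=\mu^-\}$ is invariant under translations of $\xi$, so its probability is $0$ or $1$. The last assertion follows. ∎

## 4. Finite volume Gibbs measures

On a square torus of side at least $8$, let $\mu^{V,H}$ be the Gibbs measure of (2.1). Let $S^V$ be its two-point function at $H=0$, viewed as an operator. Potentials are bounded and piecewise Hölder. Let $T(V)$ be the upper limit, as the mesh tends to zero, of the supremum over $H$ of the Poincaré constant of the lattice measure. The classical facts (B1)–(B6) are stated in Appendix B.

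### 4.1. Two-point function and Poincaré constant

**Lemma 4.1.** *Let $\lambda\le1$, and let $V$ be represented by a regular periodic environment $(Y,W)$. If $g$ is supported in $Q_z$, then*
$$\langle g,S^Vg\rangle\le C\lambda^{-1}\big(1+\|W\|_{L^2(B_3(z))}\big)\|g\|_{L^{4/3}}^2.$$

*Proof.* Apply the proof of (3.3), with $p=2$, to the stationary solution on $(0,2]\times B_3(z)$. Treat the two terms containing $W$ separately:
$$\Big|\int e^{2Y}W\chi^4v^2\Big|+|\langle e^YW\psi,\chi^4v\rangle|\le\epsilon(I+J)+C_\epsilon\big(1+\|\chi W\|_{L^2}^2+\|\chi e^YW\psi\|_{H^{-1}}^2\big).$$
The covariance of $\psi_t$ is bounded by Lemma A.1(3). Schur's test then gives $\mathbf E\|\chi e^YW\psi\|_{H^{-1}}^2\le C\|\chi W\|_{L^2}^2$, and we also have $\mathbf E\psi_t(g)^2\le C\|g\|_{L^{4/3}}^2$. Consequently $\mathbf E\int_1^2I\le C(1+\|\chi W\|_{L^2}^2)$. We conclude by averaging $\mathbf Eu_t(g)^2$ over $t\in[1,2]$ and applying Hölder's inequality. ∎

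The first inequality below is a form of the Simon–Lieb inequality [S80, L80]. The second is the argument of [BD24], written with stochastic localization [CE22] and a space-dependent mass.

**Lemma 4.2.** *For $r\ge0$ we have the pointwise bounds*
$$S^V\le S^{V+r}+S^{V+r}rS^V,\qquad S^V\le S^{V+r}+S^VrS^{V+r},$$
*and*
$$T(V)\le T(V+r)\exp\|r^{1/2}S^Vr^{1/2}\|_{L^2\to L^2}.$$

*Proof.* By (B1) it suffices to work on the lattice. In (B5), insert the identity
$$1=e^{-\int rL_t}+\int_0^tr(X_s)e^{-\int rL_s}\,ds$$
and use the Markov property at time $s$. We have $z_V(L+L')=z_V(L)z_{V+2\lambda L}(L')$ and $S^{V+2\lambda L}\le S^V$. Hence $S^V\le\tilde S+\tilde SrS^V$, where $\tilde S$ is given by (B5) with weight $e^{-\int rL}z_V(L)$. By (B2),
$$\log\mu^{V,0}\big(e^{-\lambda\int L\phi^2}\big)=-\lambda\int_0^1\mu^{V+2s\lambda L,0}\Big(\int L\phi^2\Big)ds$$
is nondecreasing in $V$. So $\tilde S\le S^{V+r}$. This proves the first bound, and the second is its transpose.

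Now let $\phi$ have law $\mu^{V,H}$, and let $B$ be an independent Brownian motion in $L^2$. The law $\mu_s$ of $\phi$ given $y_s=sr^{1/2}\phi+B_s$ is $\mu^{V+sr,H+r^{1/2}y_s}$. For a test function $G$, the martingale $\mu_s(G)$ has quadratic variation $\|r^{1/2}\mathrm{Cov}_s(\phi,G)\|^2ds$. By the Cauchy–Schwarz inequality and (B3),
$$\frac d{ds}E\,\mathrm{Var}_s(G)\ge-\|r^{1/2}S^{V+sr}r^{1/2}\|\;E\,\mathrm{Var}_s(G).$$
Apply the Poincaré inequality to $\mu_1$, and use $E\mu_1=\mu_0$. The lattice constants satisfy
$$T(V)\le T(V+r)\exp\int_0^1\|r^{1/2}S^{V+sr}r^{1/2}\|\,ds.\tag{4.1}$$
We conclude by (B2). ∎

Put $\mathsf g(s)=(1+\log_+\frac1s)e^{-s}$. The next proof uses the bootstrap of Brydges, Fröhlich and Sokal.

**Lemma 4.3.** *There are absolute constants $\lambda_0,c,C>0$ with the following property. Let $\lambda\le\lambda_0$, let $Y$ be smooth and periodic with $\|Y\|_{\mathcal C^{1-\kappa}}\le1$, and let $V\ge V_Y+\frac12$. Then $S^V(x,y)\le C\mathsf g(c|x-y|)$ and $T(V)\le C$.*

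*Proof.* Fix $r_0$. For $r\in[\frac12,r_0]$, write $S=S^{V_Y+r}$, and let $G_r$ be the lattice Green function of $-\Delta+V_Y+r$. By the resolvent identity, its difference with the flat Green function converges uniformly as the mesh $\mathsf a$ tends to zero. So for small mesh, Lemma A.1(3) gives
$$G_r(x,y)\le C\mathsf g\big(2c\sqrt r\,(|x-y|\vee\mathsf a)\big),\qquad|G_r(x,x)-G_{\mathsf a}|\le C\log(2+r),$$
where $G_{\mathsf a}$ is the Wick counterterm. Integration by parts and (B4) give
$$|S-G_r|(x,y)\le3\lambda\int G_r(x,z)\,|S(z,z)-G_{\mathsf a}|\,S(z,y)\,dz+6\lambda^2\iint G_r(x,z)S(z,z')^3S(z',y)\,dz\,dz'.$$
Hence $\mathsf e=\sup_{x,y}e^{c\sqrt r|x-y|}|S-G_r|(x,y)$ satisfies
$$\mathsf e\le C\frac\lambda r\big(\log(2+r)+\mathsf e\big)(1+\mathsf e)+C\frac{\lambda^2}{r^2}(1+\mathsf e)^4.$$
On a fixed lattice, $\mathsf e$ is continuous in $\lambda$ and vanishes at $\lambda=0$. So $\mathsf e\le C\lambda\log(2+r)/r$ for $\lambda\le\lambda_0$. With (B2), the case $r=\frac12$ proves the first claim.

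As $\mathcal H_Y\ge0$, we also get $\|S^{V_Y+r}\|\le\frac1r+Cr^{-2}\log(2+r)+o(1)$ on $[\frac12,r_0]$. By (B2) and (B6), we can choose $r_0$, depending on $Y$, so that $\int_{r_0}^\infty(\|S^{V_Y+r}\|-\frac1r)_+dr\le1$ for every mesh. Apply (4.1) with a constant mass $M\to\infty$. On a fixed lattice, convexity gives $T(V+M)\le(1+o(1))/M$. Thus $T(V)\le C$. ∎

### 4.2. Comparison with a boundary field

Let $(Y,W)$ be the environment of Proposition 2.1, and let $\lambda\le\lambda_0$. For a large integer $R$, identify the sides of $[-4R,4R]^2$. Let $\omega$ be a cutoff equal to $1$ on $[-3R,3R]^2$ and to $0$ within distance $10$ of the boundary. On this torus consider the regular environment
$$\big(\omega Y_{1/n},\,W_R\big),\qquad W_R=m+\omega(W-m).$$
Denote the associated objects by $\mu^H_{R,n}$, $S_{R,n}$ and $T_{R,n}$. Let $\chi_R$ be smooth with values in $[0,1]$, equal to $0$ on $[-R,R]^2$ and to $1$ outside $[-R-1,R+1]^2$. Put $\mathsf W=1+|m|+\max_z\|W\|_{\mathcal C^{1/2}(Q_z)}$, the maximum being over the squares of the torus. Fix a test function $f\ge0$ of integral one, and take $R$ large compared with its support.

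**Proposition 4.4.** *For $t\ge2$, $p\ge1$ and a constant $H\ge1$,*
$$\mathbf Eu_t^+(f)\le\limsup_{n\to\infty}\Big[\mu^{H\chi_R}_{R,n}(\phi(f))+\langle f,S_{R,n}f\rangle^{1/2}e^{H^2\langle1,S_{R,n}1\rangle-(t-1)/T_{R,n}}\Big]+C_p\,tR^2\big(\mathsf W^C/H\big)^p.$$
*Here $C$ is absolute, and $C_p$ depends only on $p$, $\lambda$ and $f$.*

*Proof.* After time $\frac12$, the process $u^+$ is the limit of solutions $u$ for the environments $(Y_{1/n},W)$. The variables $u_t(f)$ are uniformly integrable by Proposition 3.2. So it suffices to bound $\mathbf Eu_t(f)$ for fixed $n$.

Let $\tilde u$ be the torus solution driven by the restriction of $\zeta$, defined as follows. It is stationary with the constant field $H$ up to time $1$, and it has field $H\chi_R$ afterwards. In $(-3R,3R)^2$, the remainders $v$ and $\tilde v$ solve the same equation (3.1), except that $F_0$ is larger for $\tilde v$.

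Let $\mathcal N$ be one plus the largest local $L^\infty_t\mathcal C^{-\beta}$ norm of the zero-field coefficients $F_j$ in $[0,t]\times[-3R,3R]^2$. Lemma 3.1 gives $\mathbf E\mathcal N^p\le C_ptR^2\mathsf W^p$. On $[1,t]\times[-2R,2R]^2$, Proposition 3.2 gives $v\le C\mathcal N^C$.

Every point of the parabolic boundary of this cylinder is the tip of a backward unit cylinder on which the field equals $H$. So if $H\ge C_\lambda\mathcal N^{C'}$, with $C'$ a large absolute constant, Lemma 3.4 gives $\tilde v\ge v$ on this boundary. Lemma 3.3 then gives $u_t(f)\le\tilde u_t(f)$. Otherwise we use $|u_t(f)-\tilde u_t(f)|\le C_\lambda\mathcal N^C$, which holds because the field vanishes near the support of $f$ after time $1$. By Markov's inequality, this case contributes at most the last term of the statement.

The law of $\tilde u_1$ has a density with respect to $\mu^{H\chi_R}_{R,n}$ proportional to $e^{\phi(g)}$, where $g=H(1-\chi_R)$. By (B3), the second derivative of $s\mapsto\log\mu^{H\chi_R}_{R,n}(e^{s\phi(g)})$ is at most $H^2\langle1,S_{R,n}1\rangle$. So the $L^2$ norm of the density is at most $e^{H^2\langle1,S_{R,n}1\rangle}$. Also, the variance of $\phi(f)$ is at most $\langle f,S_{R,n}f\rangle$. The Poincaré inequality gives exponential decay in $L^2$ on the lattice, and this passes to the limit by (B1). So $\mathbf E\tilde u_t(f)$ is bounded by the bracket. ∎

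**Corollary 4.5.** *Put $M_R=\sup_{H\ge1}\limsup_n\mu^{H\chi_R}_{R,n}(\phi(f))$. Then almost surely $\mathbf E\bar u^+_0(f)=\lim_{R\to\infty}M_R$. In particular, $\rho(\infty)$ is nonincreasing in $m$.*

*Proof.* For fixed $R$, Lemmas 4.1–4.3 with $r=(\frac12-W_R)_+$ bound $S_{R,n}$ and $T_{R,n}$ uniformly in $n$. Taking $H=t^{1/8}$ and $t\to\infty$ in Proposition 4.4 gives $\mathbf E\bar u_0^+(f)\le M_R$.

Conversely, take stationary torus solutions with $R,n\to\infty$ and arbitrary $H$. On any fixed compact set they eventually solve (3.1) with zero field. Along a subsequence, the coefficients converge almost surely. By compactness, every limit point is a solution on the plane, so it lies below $u^+$. Uniform integrability gives $\limsup_RM_R\le\mathbf Eu_t^+(f)$ for every $t$.

Finally, $M_R$ is nonincreasing in $m$ by (B2), and $\rho(\infty)=2\mathbb E\bar u_0^+(f)$. ∎

## 5. Traps and absence of a spectral gap

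We first build a potential well which holds the sign of the field, whatever happens around it.

**Lemma 5.1.** *There are $V_0\in C_c^\infty(B_2)$ and $M,\delta_1>0$ with the following property. Let $N\ge1$ be an integer, and let $v$ solve (3.1) on $(-2,N]\times B_6$. Assume that $\|Y\|_{\mathcal C^{1-\kappa}}\le\delta_1$, and that $F_0-Me^{-Y}\mathbf 1_{t<0}$, $F_1+V_0$ and $F_2$ have $L^\infty_t\mathcal C^{-\beta}$ norms at most $\delta_1$. Then $v\ge\frac12$ on $[0,N]\times B_1$.*

*Proof.* Suppose that $\partial_tv-\Delta v+v^3\ge0$ on $(-1,1]\times B_1(x_0)$. Comparison with the barrier $-3(1+t)^{-1/2}-3(1-|x-x_0|^2)^{-1}$ gives $v(t,x_0)\ge-6$ for $t\in[0,1]$.

Let $\underline v$ be smooth, at least $1$ on $B_1$, and equal to $50(|x|^{-2}-\frac14)$ for $|x|\ge1$. Then $\underline v<-6$ on $\partial B_3$. For some $r_0<2$ we have $-\Delta\underline v+\underline v^3<0$ on $\{r_0\le|x|\le3\}$. Choose $V_0\le0$ supported in $B_2$, and so negative on $B_{r_0}$ that
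$$-\Delta\underline v+V_0\underline v+\underline v^3<0\quad\text{on }\bar B_3.$$
By Lemma 3.4 we can fix $M$ so that $v_0\ge\underline v$ on $\bar B_3$.

We claim that for small $\delta_1$, the inequality $v_k\ge\underline v$ on $\bar B_3$ implies both $v_{k+1}\ge\underline v$ on $\bar B_3$ and $v\ge\frac12$ on $[k,k+1]\times B_1$. If not, let $\delta_1\to0$ and shift time. Compactness gives a solution of
$$\partial_tv-\Delta v+V_0v+v^3=M'\mathbf 1_{t<0}\quad\text{on }(-1,1]\times B_5,$$
with $M'\in\{0,M\}$ and $v_0\ge\underline v$ on $\bar B_3$. By the barrier, $v>\underline v$ on $[0,1]\times\partial B_3$. The strong maximum principle then gives $v>\underline v$ on $(0,1]\times\bar B_3$. So the claim holds for the approximating solutions, a contradiction. The lemma follows by induction on $k$. ∎

**Theorem 5.2.** *There is an absolute constant $C$ such that the following holds for all $\lambda,\sigma>0$ and $m\in\mathbb R$.*

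1. *For large $t$, we have $\rho(t)\ge t^{-C\lambda/\sigma^2}$.*
2. *For almost every $\xi$, no invariant probability measure $\mu$ has a spectral gap. That is, there are no $C',\gamma>0$ such that $\|P_tG-\mu(G)\|_{L^2(\mu)}\le C'e^{-\gamma t}\|G\|_{L^2(\mu)}$ for all $t\ge0$ and all bounded measurable $G$.*

*Proof.* Rescale by a small $\ell$, and write $\lambda_\ell=\ell^2\lambda$ and $\sigma_\ell=\ell\sigma$. For small $\ell$ we have $|m_\ell|\le\delta$.

Put $\xi'=\xi-V_0/\sigma_\ell$. Let $\mathcal T_\ell$ be the event that $\nu_z(\xi')=0$ for all $|z|\le10$. The event that $\nu_z(\xi)=0$ for these $z$ has probability at least $\frac34$, and $\mathbb P(\xi(V_0)\le0)=\frac12$. So the Cameron–Martin formula gives
$$\mathbb P(\mathcal T_\ell)\ge\tfrac14\exp\big(-\|V_0\|_{L^2}^2/2\sigma_\ell^2\big).\tag{5.1}$$
The regularized potentials of $\xi$ and $\xi'$ differ by $(V_0)_\varepsilon$. We may therefore describe the dynamics by the environment $(Y(\xi'),W(\xi')+V_0)$. On $\mathcal T_\ell$, its second component is within $C\delta$ of $V_0$ in $\mathcal C^{1/2}(B_6)$.

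Let $u^{(\pm)}$ be solutions started at time $-2$ and forced during $[-2,0]$ by $H=\pm\lambda_\ell^{-1/2}M\chi$, where $\chi$ is a cutoff equal to $1$ on $B_6$. By Lemma 3.1, the bounds
$$\lambda_\ell^{k/2}\|:\!\psi_s^k\!:\|_{\mathcal C^{-\beta}(B_6)}\le\delta\qquad(k\le3,\ -2\le s\le N)$$
hold with conditional probability at least $1-CNe^{-c/\lambda_\ell}$. On this event and on $\mathcal T_\ell$, Lemma 5.1 applies to $\pm v^{(\pm)}$, provided $\delta$ is small. Thus
$$\pm v^{(\pm)}\ge\tfrac12\quad\text{on }[0,N]\times B_1.\tag{5.2}$$

For $t>0$, both $u^{(\pm)}$ solve the unforced equation. So (5.2) implies $w_s(0)\ge\lambda_\ell^{-1/2}/3\ge1$ for $0<s\le N$. Choose $\ell$ with $c/\lambda_\ell=2\log t$, and take $N=\lceil t/\ell^2\rceil$. For large $t$, (5.2) then has conditional probability at least $\frac12$ on $\mathcal T_\ell$. Hence $\rho(t)\ge\frac12\mathbb P(\mathcal T_\ell)$. Since $\sigma_\ell^{-2}=(2\lambda/c\sigma^2)\log t$, the first assertion follows from (5.1).

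For the second, use the ergodicity of $\xi$ under translations. Almost surely, for every small dyadic $\ell$, some translate of the rescaled noise belongs to $\mathcal T_\ell$. Centre the coordinates there. Suppose that $\mu$ has a gap $\gamma$, which becomes $\gamma\ell^2$ after rescaling. Start $u^{(\pm)}$ from $\mu$, and let $\pi^\pm$ be their laws at time $0$. By Girsanov's theorem, $\|d\pi^\pm/d\mu\|_{L^2(\mu)}\le e^{C/\lambda_\ell}$.

Take $N=\lfloor e^{c/2\lambda_\ell}\rfloor$ and $G=\mathbf 1_{u(f)>0}$, where $f\ge0$ has integral one and is supported in $B_1$. By (5.2) and the bound on $\psi$, for small $\ell$,
$$\tfrac12\le\pi^+(P_NG)-\pi^-(P_NG)\le2C'e^{C/\lambda_\ell}e^{-\gamma\ell^2N}.$$
The right side tends to zero with $\ell$, a contradiction. ∎

## 6. Polynomial ergodicity at high temperature

By (2.2), large mass reduces to $m=1$, with $\lambda,\sigma$ small and $\lambda/\sigma^2$ fixed. We work on the torus of Section 4.2, with potential $V$. Let $\Lambda$ index its $64R^2$ unit squares, and put
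$$r=(\tfrac12-W_R)_+,\qquad b_z=\|r\|_{L^2(Q_z)},\qquad\mathcal B=\{z\in\Lambda:\nu_z>0\}.$$
The function $r$ is supported in the squares of $\mathcal B$. For $A\subset\mathcal B$, let $r_A$ be its restriction to the squares of $A$, and set
$$S^A=S^{V+r-r_A},\qquad s^A(x,y)=\|\mathbf 1_{Q_x}S^A\mathbf 1_{Q_y}\|_{L^{4/3}\to L^4}.$$
Thus $S^{\mathcal B}=S_{R,n}$. Lemma 4.3 gives $s^\emptyset(x,y)\le Ce^{-2\gamma|x-y|}$, with $\gamma>0$ absolute. Positive definiteness gives $s^A(x,y)^2\le s^A(x,x)s^A(y,y)$. By Lemma 4.1 and (B2), the numbers $b_z$, $s^A(z,z)$ and $b_zs^A(z,z)$ are all at most
$$N_z:=C_1\lambda^{-1}(1+\bar\nu_z^2),$$
where $C_1\ge1$ is absolute. Write $N(A)=\sum_{z\in A}N_z$. With $c$ as in (2.3), put $\theta=c\lambda/4C_1\sigma^2$. Then
$$\mathbb E\big[\mathbf 1_{A\subset\mathcal B}\,e^{2\theta N(A)}\big]\le e^{-c|A|/2\sigma^2}\qquad(A\subset\Lambda).\tag{6.1}$$

A *chain* is a sequence $\pi=(z_1,\dots,z_k)$ of $k\ge1$ distinct points. Its length is $|\pi|=\sum_i|z_i-z_{i+1}|$, and its weight is
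$$\mathsf p(\pi)=\mathsf K^ke^{\theta N(\pi)-\gamma|\pi|/2}.$$
Here $\mathsf K\ge1$ is a large constant depending only on $\theta$.

**Lemma 6.1.** *If every chain in $A$ has weight at most $\Theta$, where $\Theta\ge1$, then $s^A(x,y)\le C\Theta e^{-\gamma|x-y|}$.*

*Proof.* Multiplication by $r_{\{z\}}$ maps $L^4$ to $L^{4/3}$ with norm $b_z$. So the two pointwise bounds of Lemma 4.2 give
$$s^A(x,y)\le s^\emptyset(x,y)+\sum_{z\in A}s^\emptyset(x,z)\,b_z\,s^A(z,y),\qquad s^A(z,y)\le(1+N_z)\,s^{A\setminus\{z\}}(z,y).$$
We have $b_z(1+N_z)\le4\theta^{-2}e^{\theta N_z}$. Iterating,
$$s^A(x,y)\le Ce^{-2\gamma|x-y|}+C\sum_{\pi\subset A}(4C\theta^{-2})^ke^{\theta N(\pi)}e^{-2\gamma(|x-z_1|+|\pi|+|z_k-y|)}.$$
Use the bound on the weights, and take out the factor $e^{-\gamma|x-y|}$ by the triangle inequality. The chains with $k$ points then contribute at most
$$C\Theta e^{-\gamma|x-y|}\Big(4C\theta^{-2}\mathsf K^{-1}\sum_ze^{-\gamma|z|/2}\Big)^k.$$
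We choose $\mathsf K$ so that the bracket is at most $\frac12$. ∎

Applying Lemma 4.2 to all bad squares at once with a trace bound would cost their total number, which is of order $R^2$. We pay this price only for the squares that lie on exceptionally heavy chains.

**Proposition 6.2.** *Let $\sigma$ be small enough, depending on $\theta$, and let $t\ge1$. With probability at least $1-4t^{-\theta/4}$, we have for all $n$*
$$T_{R,n}\le t^{1/4}e^{C_\theta(\log R)^3},\qquad s^{\mathcal B}(x,y)\le CR^2t^\theta e^{-\gamma|x-y|}.$$

*Proof.* Put $q(\pi)=\mathsf K^ke^{-\gamma|\pi|/2}e^{-ck/2\sigma^2}$. For small $\sigma$, the sum of $q$ over all chains in $\Lambda$ is at most $|\Lambda|$. By (6.1), disjoint chains $\pi_1,\dots,\pi_l$ satisfy
$$\mathbb E\prod_i\mathbf 1_{\pi_i\subset\mathcal B}\,\mathsf p(\pi_i)e^{\theta N(\pi_i)}\le\prod_iq(\pi_i).\tag{6.2}$$
Take $l=1$. With probability at least $1-t^{-\theta}$, all chains in $\mathcal B$ have weight at most $|\Lambda|t^\theta$. Lemma 6.1 then gives the second bound.

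Call a chain in $\mathcal B$ *heavy* if its weight exceeds $|\Lambda|$. Let $A_1$ be the union of a maximal family of disjoint heavy chains, and let $A_2=\mathcal B\setminus A_1$. Summing (6.2) over families, as in the disjointness lemma of [ET90], gives
$$\mathbb Ee^{\theta N(A_1)}\le\sum_{l\ge0}\frac1{l!}\Big(\frac1{|\Lambda|}\sum_\pi q(\pi)\Big)^l\le e.$$
So $N(A_1)\le\frac14\log t$ with probability at least $1-et^{-\theta/4}$.

Apply Lemma 4.2 first with $r_{A_1}$ and then with $r_{A_2}$, and use Lemma 4.3. This gives
$$\log T_{R,n}\le C+\|r_{A_1}^{1/2}S^{\mathcal B}r_{A_1}^{1/2}\|+\|r_{A_2}^{1/2}S^{A_2}r_{A_2}^{1/2}\|.$$
Multiplication by $r_{\{z\}}^{1/2}$ maps $L^2$ to $L^{4/3}$ with norm $b_z^{1/2}$. So the $(x,y)$ block of either operator has norm at most $(N_xN_y)^{1/2}$. Hence the first norm is at most $N(A_1)$.

The set $A_2$ contains no heavy chain. One-point chains show that $N_z\le\theta^{-1}\log|\Lambda|$ on $A_2$. By Lemma 6.1, the blocks of the second operator then have norm at most
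$$C_\theta\log R\,\min\big(1,R^2e^{-\gamma|x-y|}\big).$$
Schur's test bounds this operator by $C_\theta(\log R)^3$. None of the events used depends on $n$. ∎

We can now prove our main result.

**Theorem 6.3.** *There are absolute constants $c,C>0$ with the following property. For all $\lambda,\sigma>0$ there is $m_0$ such that, for $m\ge m_0$ and large $t$,*
$$t^{-C\lambda/\sigma^2}\le\rho(t)\le t^{-c\lambda/\sigma^2}.$$
*Moreover, for almost every $\xi$, every ball $B$ and every $k$, we have $\mathbf E\|w_t\|_{L^\infty(B)}=O(t^{-k})$.*

*Proof.* The lower bound is Theorem 5.2. For the rest, rescale to $m=1$, which changes time by a constant factor. Apply Proposition 4.4 with
$$R=\lceil(\log t)^2\rceil,\qquad H=t^{1/8}.$$
Let $\Omega_t$ be the event of Proposition 6.2, intersected with $\{\mathsf W^C\le t^{1/16}\}$, where $C\ge1$ is the constant of Proposition 4.4. Since $\mathsf W$ has all moments, $\mathbb P(\Omega_t^c)\le5t^{-\theta/4}$ for large $t$.

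On $\Omega_t$, each of the three terms of Proposition 4.4 is $O(t^{-k})$ for every $k$, with deterministic constants.

- Integrating (B3) in the field gives $\mu^{H\chi_R}_{R,n}(\phi(f))\le H\langle f,S_{R,n}\chi_R\rangle\le CHR^4t^\theta e^{-\gamma R/2}$.
- Lemma 4.1 gives $H^2\langle1,S_{R,n}1\rangle\le t^{1/2}$, and Proposition 6.2 gives $T_{R,n}\le t^{1/3}$. So the exponential is at most $\exp(t^{1/2}-t^{2/3}/2)$.
- The last term is at most $C_ptR^2t^{-p/16}$, with $p$ arbitrary.

Thus $\mathbf Ew_t(f)\le C_kt^{-k}$ on $\Omega_t$. The Cauchy–Schwarz inequality on $\Omega_t^c$ gives $\rho(t)=\mathbb Ew_t(f)=O(t^{-\theta/8})$. This proves the upper bound, since $\theta$ is an absolute multiple of $\lambda/\sigma^2$.

By the Borel–Cantelli lemma, almost surely $\Omega_{2^j}$ holds for all large $j$. By monotonicity in $t$, $\mathbf Ew_t(f)=O(t^{-k})$ almost surely. Take $f$ positive on $\bar B$. Interpolating between this $L^1$ bound and the Hölder bound of Proposition 3.2 gives the last claim. ∎

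## 7. Phase transition

Very negative mass reduces to $m=-1$, with $\lambda,\sigma$ small. Let $D=(-4,16)\times(0,4)$. Fix test functions $f_1,f_2\ge0$ of integral $\frac12$, supported in $(-4,0)\times(0,4)$ and in $(12,16)\times(0,4)$ respectively. Let $\mu^D$ be the zero-field Gibbs measure in $D$ with Dirichlet boundary condition and the same counterterm as before. The next proof uses the variational method of [BG20], in a transport form.

**Lemma 7.1.** *There are absolute constants $b,C>0$ with the following property. Let $(Y,W)$ be regular, with $\|Y\|_{\mathcal C^{1-\kappa}}\le\epsilon$ and $\|W+1\|_{L^\infty(D)}\le\epsilon$. If $\epsilon$ and $\lambda$ are small, then*
$$\mu^D\big[(2b-\lambda\phi(f_1)\phi(f_2))_+\big]\le C(\epsilon+\sqrt\lambda).$$

*Proof.* On $H^1_0(D)$, put
$$\mathcal E(v)=\int\tfrac12|\nabla v|^2-\tfrac12v^2+\tfrac14v^4,\qquad\mathcal A(v)=1+\|v\|_{H^1}^2+\|v\|_{L^4}^4.$$
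The first Dirichlet eigenvalue of $D$ is less than $1$, so $\mathcal E_0=\min\mathcal E<0$. If $v$ is a minimizer then so is $|v|$, and the strong maximum principle shows that $v$ has a strict sign. Minimizing sequences are precompact. So for some $b>0$ we have $v(f_1)v(f_2)\ge3b$ on minimizers, and for all $v$,
$$(2b-v(f_1)v(f_2))_+\le C(\mathcal E(v)-\mathcal E_0),\qquad\mathcal A(v)\le C(1+\mathcal E(v)-\mathcal E_0).\tag{7.1}$$

Let $\mu_0$ be the centred Gaussian measure whose covariance $G^D$ is the Dirichlet Green function of $\mathcal H_Y+1$. Then $\mu^D=\mathcal Z^{-1}e^{-\mathcal F}\mu_0$, where
$$\mathcal F(\phi)=\int_D\tfrac\lambda4:\!\phi^4\!:+\tfrac12(W-1):\!\phi^2\!:.$$
By the maximum principle, $0\le G^D\le G^Y_1$, and $(G_1^Y-G^D)(x,x)\le C(1+|\log\operatorname{dist}(x,\partial D)|)$. By Lemma A.1(3), our counterterm therefore differs from the variance of $\mu_0$ by a function bounded in every $L^p(D)$. Let $\psi$ have law $\mu_0$. The usual covariance computation shows that its Wick powers, multiplied by bounded functions supported in $\bar D$, have bounded moments in $\mathcal C^{-1/4}$.

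Put
$$\mathcal G(\psi,v)=\lambda\mathcal F(\psi+\lambda^{-1/2}e^Yv)+\tfrac12\int e^{2Y}(|\nabla v|^2+v^2).$$
The last term is $\lambda/2$ times the squared Cameron–Martin norm of the shift. Expand $\mathcal F$, and bound the terms containing $\psi$ as in (3.2) with $p=2$. This gives
$$|\mathcal G(\psi,v)-\mathcal E(v)|\le C(\epsilon+\sqrt\lambda)(\mathcal A(v)+\mathfrak n(\psi)),\qquad\mu_0(\mathfrak n)\le C.\tag{7.2}$$

Talagrand's inequality [T96, FU04] provides a coupling $\phi=\psi+\lambda^{-1/2}e^Yv$ of $\mu^D$ and $\mu_0$ for which half the mean squared Cameron–Martin norm of the shift is at most $\operatorname{Ent}(\mu^D|\mu_0)$. This entropy equals $-\log\mathcal Z-\mu^D(\mathcal F)$. On the other hand, we can shift by a minimizer $v_*$ of $\mathcal E$ and apply Jensen's inequality. Together these give
$$E\,\mathcal G(\psi,v)\le-\lambda\log\mathcal Z\le E\,\mathcal G(\psi,v_*).$$
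By (7.1) and (7.2), $E[\mathcal E(v)-\mathcal E_0]\le C(\epsilon+\sqrt\lambda)$. Finally,
$$|\sqrt\lambda\,\phi(f_i)-v(f_i)|\le C\epsilon\|v\|_{L^2}+\sqrt\lambda|\psi(f_i)|,$$
so the first bound in (7.1) completes the proof. ∎

**Theorem 7.2.** *For all $\lambda,\sigma>0$ there is $m_c\in\mathbb R$ with the following properties. If $m>m_c$, then $\rho(t)\to0$, and almost surely (1.1) has a unique invariant measure, which attracts every initial condition. If $m<m_c$, then almost surely $\mu^+\ne\mu^-$.*

*Proof.* By Theorem 3.5, Corollary 4.5 and Theorem 6.3, it suffices to show that $\rho(\infty)>0$ when $m=-1$ and $\lambda,\sigma$ are small. We bound $\mu^{\chi_R}_{R,n}(\phi(f))$ from below, with $f=f_1+f_2$. We work on a lattice of small mesh $\mathsf a$.

*The random cluster representation.* As in [GPPS25], open each edge $xy$ with probability $1-e^{-2(\phi_x\phi_y)_+}$, independently given $\phi$. For a cluster $\mathsf C$, put $\mathsf m_{\mathsf C}(g)=\mathsf a^2\sum_{x\in\mathsf C}g(x)|\phi_x|$. Given $|\phi|$ and the edges, the signs of the clusters are independent, with means $\tanh\mathsf m_{\mathsf C}(\chi_R)$. Hence the lattice measure satisfies
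$$\mu^{\chi_R}_{R,n}(\phi(f))=E\sum_{\mathsf C}\mathsf m_{\mathsf C}(f)\tanh\mathsf m_{\mathsf C}(\chi_R).\tag{7.3}$$

Condition on $|\phi|$ outside $D$ and on the edges with no endpoint in $D$. Then the pair formed by $|\phi|$ and the edges inside $D$ dominates the corresponding pair for $\mu^D$. Indeed, with respect to a product measure, the density of $|\phi|$ is an Ising partition function with couplings $|\phi_x||\phi_y|$ and nonnegative fields, on the graph where exterior clusters are contracted. By the Griffiths inequalities, the Dirichlet partition function is log-supermodular in $|\phi|$, and the ratio of the two is increasing. So the FKG inequality gives domination for $|\phi|$. Given $|\phi|$, the random cluster measure is monotone in the couplings, the fields and the wiring.

*One rectangle.* Let $\Sigma=\lambda\sum_{\mathsf C}\mathsf m_{\mathsf C}(f_1)\mathsf m_{\mathsf C}(f_2)$, where the sum is over the clusters of the configuration restricted to $D$. Call $D$ *good* if $\Sigma\ge b$. This event is increasing. Under $\mu^D$, the variable $\Sigma$ is the conditional expectation of $\lambda\phi(f_1)\phi(f_2)$ given $|\phi|$ and the edges. Suppose that $\nu$ vanishes on the squares meeting $D$. By Jensen's inequality, Lemma 7.1 and (B1), for small mesh,
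$$P(D\text{ is not good}\mid\text{exterior})\le b^{-1}\mu^D\big[(2b-\lambda\phi(f_1)\phi(f_2))_+\big]\le C(\delta+\sqrt\lambda).\tag{7.4}$$

*Coarse graining.* Call the squares $8z+[0,4]^2$ *sites*. To each pair of neighbouring sites attach the copy of $D$ which contains both and extends by $4$ beyond each. A site is *open* if its four rectangles are good. In a good rectangle, every cluster contributing to $\Sigma$ crosses both sites in the long direction of the rectangle. Horizontal and vertical crossings of a square intersect. So along a path of open sites, all contributing clusters belong to a single cluster $\mathsf C$.

Let $z_R$ be a site near $(2R,0)$, and suppose it is joined to the site at the origin by open sites. Then $\mathsf m_{\mathsf C}(f_1)\mathsf m_{\mathsf C}(f_2)\ge b/\lambda$, so $\mathsf m_{\mathsf C}(f)\ge2\sqrt{b/\lambda}$. Since $\chi_R=1$ near $z_R$, we get in the same way $\mathsf m_{\mathsf C}(\chi_R)\ge c\sqrt{b/\lambda}$. The sum in (7.3) is then at least some $c_\lambda>0$.

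Use only sites whose rectangles lie in $[-3R,3R]^2$. If the two sites are not joined, they are separated by a $*$-connected set of $k\ge1$ closed sites, lying within distance $Ck$ of one of them. There are at most $C^k$ such sets. In each we choose $\lceil ck\rceil$ mutually distant sites.

Put $p_z=1$ if $\nu$ does not vanish on the rectangles of the site $z$, and $p_z=C(\delta+\sqrt\lambda)$ otherwise. By (7.4), the chosen sites are all closed with probability at most $\prod p_z$. Their variables $p_z$ are independent, with mean at most $C(\delta+\sqrt\lambda+e^{-c/\sigma^2})$. So the sum of these products over all separating sets has mean at most $\frac14$ when $\delta,\lambda,\sigma$ are small. This sum depends neither on $n$ nor on the mesh.

With probability at least $\frac12$ the sum is at most $\frac12$, and then $M_R\ge c_\lambda/2$. This holds for every large $R$. By Corollary 4.5, $\mathbf E\bar u_0^+(f)\ge c_\lambda/2$ with probability at least $\frac12$. Hence $\rho(\infty)>0$. ∎

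## Appendix A. The heat semigroup of an environment

Write $B^\alpha_p=B^\alpha_{p,\infty}$. Let $G_r^Y$ be the kernel of $(\mathcal H_Y+r)^{-1}$, and recall that $k_t=e^{-t\mathcal H_Y}-e^{t\Delta}$.

**Lemma A.1.** *Let $\|Y\|_{\mathcal C^{1-\kappa}}\le1$ and $t\le1$.*

1. *For $p\in[1,\infty]$ and $-\frac9{10}\le\alpha\le\alpha'\le\frac74$ with $\alpha'\ge0$, we have $\|e^{t\mathcal L}\|_{B^\alpha_p\to B^{\alpha'}_p}\le Ct^{-(\alpha'-\alpha)/2}$. The same holds with polynomial weights, and $e^{t\mathcal L}f$ depends continuously on $Y$ for local convergence.*
2. *We have $\|k_t\|_{L^2\to L^\infty}\le Ct^{-1/10}$ and $\|k_t\|_{L^2\to\mathcal C^{1/2}}\le Ct^{-2/5}$.*
3. *For $r\ge\frac12$, we have $0\le G^Y_r(x,y)\le C\mathsf g(c\sqrt r|x-y|)$ and $|G_r^Y-G_r^0|\le C$. The same holds on tori of side at least $8$.*

*Proof.* The function $g_t=e^{t\mathcal L}f$ solves
$$g_t=e^{t\Delta}f+2\int_0^te^{(t-s)\Delta}(\nabla Y\cdot\nabla g_s)\,ds,$$
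and $\|\nabla Y\cdot\nabla g\|_{B_p^{-\kappa}}\le C\|g\|_{B_p^{1+2\kappa}}$. For short times this is a contraction in the norm $\sup_tt^{(1+2\kappa-\alpha)_+/2}\|g_t\|_{B_p^{1+2\kappa}}$, with or without weights. Inserting the result in the integral proves the first bound. The same formula gives continuity in $Y$, at the cost of a slightly worse weight.

For $\alpha\le1$, the integral also shows that $e^{t\mathcal L}-e^{t\Delta}$ obeys the first bound with an extra factor $t^{(1-3\kappa)/2}$. Split the time interval in two halves and use $B^1_2\subset B^0_\infty$. This bounds $e^{t\mathcal L}-e^{t\Delta}$ from $L^2$ to $\mathcal C^{\alpha'}$ by $Ct^{-(3\kappa+\alpha')/2}$, for $0<\alpha'\le\frac12$. The operator $e^Ye^{t\Delta}e^{-Y}-e^{t\Delta}$ has kernel $(e^{Y(x)-Y(y)}-1)e^{t\Delta}(x,y)$, and satisfies the same bound. This proves the second assertion.

Aronson's Gaussian bound [A67] for $\mathcal L$ gives the first bound in the third assertion. By symmetry and the second assertion, $\|k_t\|_{L^1\to L^\infty}\le Ct^{-3/5}$. Integrating in time gives the other bound. On a torus, we periodize. ∎

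## Appendix B. Lattice approximation and correlation inequalities

On a lattice of mesh $\mathsf a$, integrals denote Riemann sums. The measure $\mu^{V,H}$ is proportional to
$$\exp\Big(-\int\tfrac12|\nabla\phi|^2+\tfrac12(V-3\lambda G_{\mathsf a})\phi^2+\tfrac\lambda4\phi^4-H\phi\Big)\,d\phi,$$
where $G_{\mathsf a}$ is the diagonal value of $(1-\Delta)^{-1}$ on $\mathsf a\mathbb Z^2$. We use the following known facts.

**(B1) Convergence.** On a fixed torus, or on a rectangle with Dirichlet condition, the lattice and continuum free fields can be coupled so that the densities converge in every $L^p$ [GRS75, S74]. So the measures converge, together with exponential moments of linear observables. Applied to two independent copies, this shows that the two-point functions converge as $L^2$ kernels. On a torus, for Hölder $V$ and $H$, the stationary lattice Langevin dynamics converges in law to a stationary solution of (2.1). This is the two-dimensional, simpler, case of the lattice approximation in [HM18, ZZ18]. The coefficients $V$ and $H$ only add a bounded affine term to the fixed point problem of [DD03].

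**(B2) Griffiths inequalities** [S74]. The function $S^V(x,y)$ is nonnegative and nonincreasing in $V$. So is $\mu^{V,H}(\phi_x)$ when $H\ge0$.

**(B3) Ding–Song–Sun inequality** [DSS23], [BD24, Section 2]. For every $H$, the covariance of $\phi_x$ and $\phi_y$ under $\mu^{V,H}$ lies in $[0,S^V(x,y)]$.

**(B4) Skeleton inequalities** [BFSo83]. At $H=0$, the fourth cumulant of $\phi_{x_1},\dots,\phi_{x_4}$ lies between $-6\lambda\int\prod_iS^V(x_i,z)\,dz$ and $0$.

**(B5) Random walk representation** [BFSp82]. Let $X$ be the walk generated by the lattice Laplacian, and let $L_t$ be its occupation density. Then
$$S^V(x,y)=\int_0^\infty E_x\big[\mathsf a^{-2}\mathbf 1_{X_t=y}\,z_V(L_t)\big]dt,\qquad z_V(L)=e^{-\int(V-3\lambda G_{\mathsf a})L+\lambda L^2}\,\mu^{V,0}\big(e^{-\lambda\int L\phi^2}\big).$$

**(B6) Large constant mass** [BD24, Proposition 4.1]. For each $a\in\mathbb R$ and large constant $r$, we have $\|S^{a+r}\|_{L^2\to L^2}\le\frac1r+p(r)$. The function $p$ is integrable at infinity and does not depend on the mesh.
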